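\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Almost Invariant Sets and the Recognition of $3$-Manifold Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a finitely presented subgroup of $GL(n,\mathbb{C})$ which satisfies Poincar\'e duality in dimension $3$ is the fundamental group of a closed $3$-manifold as soon as it has one nontrivial almost invariant subset, over any subgroup. In particular this holds if the group splits, or if it contains a closed surface group, however badly the translates of that surface cross. The main new idea is to use the surface to drill a closed curve out of the group. The drilled group is then recognised by means of regular neighbourhoods.
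\end{abstract}

\section*{Introduction}

The theory of canonical decompositions for groups began with the work of Kropholler \cite{Kr} on Poincar\'e duality groups. Behind it lies the question of Wall whether every finitely presented Poincar\'e duality group of dimension $3$, or $PD_3$-group, is the fundamental group of a closed aspherical $3$-manifold. See \cite{Wall} and \cite{Hi} for surveys. In \cite{SS2}, Scott and Swarup developed the view that a splitting of a group corresponds to an embedded surface, and an almost invariant set to an immersed one. In this paper we show that, for linear groups, a single immersed surface is enough to answer Wall's question.

\medskip
\noindent\textbf{Main Theorem.} \textit{Let $G$ be a finitely presented $PD_3$-group which is linear over $\mathbb{C}$. Then the following conditions are equivalent.
\begin{enumerate}
\item $G$ is the fundamental group of a closed aspherical $3$-manifold.
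\item $G$ contains the fundamental group of a closed aspherical surface.
\item $G$ has a nontrivial almost invariant subset over some subgroup.
\item $G$ has a finitely generated subgroup of infinite index which is not free.
\end{enumerate}}

In particular such a group is a $3$-manifold group if it splits over any subgroup whatever. In place of linearity, we need only that $G$ is residually finite and virtually satisfies the Atiyah Conjecture. See Theorem \ref{main}.

Previous positive answers to Wall's question have required much more structure. Bowditch \cite{Bo} treated groups with an infinite cyclic normal subgroup. Hillman and Kochloukova \cite{HK} treated groups which map onto $\Z$ with finitely generated kernel, and Kielak \cite{Ki} gave a criterion for this to happen virtually. Thomas \cite{Th} considered groups which are assumed to have a hierarchy. For word hyperbolic groups the question is Cannon's Conjecture. Markovic \cite{Ma} proved this when there are enough quasiconvex surface subgroups to separate points of the boundary, and a general proof has recently been announced \cite{OA}. We do not assume hyperbolicity, and we use neither of these last two results.

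The work closest to ours is that of Kapovich and Kleiner \cite{KK}. They showed that a one-ended subgroup of type $FP_2$ and of infinite index has an algebraic compact core, whose boundary consists of surface groups, and they proposed to use this to build a hierarchy. Their theorem was applied by Castel \cite{Ca} to the JSJ-decomposition, and by Boileau and Boyer \cite{BB} to the Tits alternative. There are three difficulties in carrying out their proposal.

\begin{itemize}
\item A finitely generated subgroup of a $PD_3$-group is not known to be $FP_2$.
\item Even for a pair with nonempty boundary, one must find embedded surfaces along which to cut. Wall's question is open for such pairs too \cite{DH}.
\item In the closed case a surface subgroup need not lead to any splitting. For manifolds, the passage from immersed surfaces to an embedded surface in a finite cover is Agol's theorem \cite{Ag}, which depends on hyperbolic geometry.
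\end{itemize}

We now describe our ideas, starting with the third difficulty. In topology, any closed manifold acquires a boundary when a knot is removed. One cannot in general remove a knot from a Poincar\'e complex, because duality is not a local property. However, a surface subgroup $S$ gives a plane in the universal cover whose two sides can be made contractible, and a line in such a plane is unknotted. We use this to drill out, in a finite cover, a closed curve which has a power in $S$. The other translates of the plane play no role. The result is a complex with torus boundary which satisfies duality over its own fundamental group.

We know almost nothing about this new group, and in particular it need not appear to be linear. We factor out the part of it which we cannot control, at the price of keeping duality only over $\Q$. A count of $L^2$-dimensions, combined with a study of coends, shows that the quotient is locally indicable. A similar count removes the first difficulty for locally indicable groups.

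For the second difficulty we use the cross-connected components of \cite{SS2}. The stabiliser of such a component corresponds to a regular neighbourhood of the surfaces in it, and the boundary of its compact core turns out to be embedded. This yields a short hierarchy like those of Jaco \cite{Ja}, and hence a manifold with torus boundary. Dehn filling then recovers a subgroup of finite index in $G$.

Section \ref{prelim} contains the results which we quote. Section \ref{cores} discusses coends and proves our criterion for local indicability. Sections \ref{regnbhd}, \ref{dual} and \ref{pairs} show that locally indicable rational $PD_3$-pairs come from manifolds. Sections \ref{model} and \ref{drilling} carry out the drilling, and section \ref{recognition} proves the Main Theorem. In section \ref{extensions} we say what remains open.

\section{Preliminaries\label{prelim}}

We begin with the language of \cite{SS2}. Let $G$ be a finitely generated group, acting on the left of a Cayley graph, and let $H$ be a subgroup. A set of vertices or edges is \textit{$H$-finite} if it lies within a bounded distance of $H$. For $X\subset G$, we write $X^*$ for the complement and $\delta X$ for the set of edges joining $X$ to $X^*$. The set $X$ is \textit{almost invariant over $H$} if $HX=X$ and $\delta X$ is $H$-finite. It is \textit{nontrivial} if neither $X$ nor $X^*$ is $H$-finite.

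Let $X$ and $Y$ be nontrivial almost invariant sets over $H$ and $K$. Then $X\cap Y$ is $H$-finite if and only if it is $K$-finite \cite{Sc}, and in this case it is called \textit{small}. We say that $X$ \textit{crosses} $Y$ if none of $X\cap Y$, $X^*\cap Y$, $X\cap Y^*$, $X^*\cap Y^*$ is small. We write $X\le Y$ if $X\cap Y^*$ is small. This holds exactly when $X$ lies in a bounded neighbourhood of $Y$, so it is a transitive relation. If $X\le Y\le X$, the two sets are \textit{equivalent}.

All our actions on trees are without inversions. An oriented edge $e$ of a minimal $G$-tree determines a nontrivial almost invariant set $Z_e$ over its stabiliser, consisting of the elements which move a base vertex to the terminal side of $e$. We need the following results of Scott and Swarup. The first is in section 2 of \cite{SS2}, and the second combines Theorems 2.5 and 2.8 of \cite{SS1}.

\begin{theorem}\label{SS}
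Let $X_1,\ldots,X_n$ be nontrivial almost invariant subsets of $G$ over finitely generated subgroups $H_1,\ldots,H_n$.
\begin{enumerate}
\item The elements $g$ such that $gX_i$ crosses $X_j$ form finitely many double cosets $H_jgH_i$.
\item If there are no such elements for any $i$ and $j$, then $G$ acts minimally on a tree so that the sets $Z_e$ are, up to equivalence, the translates of the $X_i$ and $X_i^*$. Each edge stabiliser is commensurable with a conjugate of some $H_i$.
\end{enumerate}
\end{theorem}

From now on a \textit{surface group} is the fundamental group of a closed orientable surface of genus at least $1$.

\begin{definition}
A \textsl{rational $PD_3$-group} is a torsion-free group $D$ of type $FP$ over $\Q$ such that $H^*(D;\Q D)$ is the trivial module $\Q$, concentrated in degree $3$. A \textsl{rational $PD_3$-pair} is a torsion-free group $B$ of type $FP$ over $\Q$, with a finite nonempty family $\cS$ of surface subgroups, such that the same holds for $H^*(B,\cS;\Q B)$.
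\end{definition}

Thus orientability is part of the definition, and the usual duality isomorphisms hold for all modules over the rational group ring. We will use the following facts. They are stated over $\Z$ in \cite{St} and \cite{BE}, but the proofs are homological and apply equally over $\Q$.

\begin{itemize}
\item[(P1)] A subgroup of infinite index in a rational $PD_3$-group has cohomological dimension at most $2$ over $\Q$ \cite{St}.
\item[(P2)] Let $H$ be torsion-free and of type $FP$ over $\Q$. Suppose that $H^*(H;\Q H)$ is concentrated in degree $2$, where it is the kernel of the augmentation $\Q\Omega\to\Q$ for an $H$-set $\Omega$ with finitely many orbits. Then $H$, with the stabilisers of orbit representatives, is a rational $PD_3$-pair. The stabilisers are orientable $PD_2$-groups over $\Q$ by sections 4 and 6 of \cite{BE}, and so are surface groups by \cite{Bo}.
\item[(P3)] The double of a rational $PD_3$-pair is a rational $PD_3$-group. If a rational $PD_3$-group or pair splits over a surface group, relative to its boundary, then the vertex groups form rational $PD_3$-pairs with the evident boundaries. See section 8 of \cite{BE}.
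\end{itemize}

A torsion-free group $G$ \textit{satisfies the Atiyah Conjecture} if the division closure $\cD(G)$ of $\Q G$ in the algebra of operators affiliated to $G$ is a division ring. This property passes to subgroups. The standard involution of $\Q G$ extends to $\cD(G)$, and dimension over $\cD(G)$ agrees with von Neumann dimension. See chapter 10 of \cite{Lu}.

A group is \textit{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. Such groups satisfy the Atiyah Conjecture, by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JLA}. A finitely generated subgroup of $GL(n,\mathbb{C})$ embeds in $GL(n,\Z_p)$ for some prime $p$ \cite{Cas}. Thus it is residually finite, and by Farkas and Linnell \cite{FL} it has a subgroup of finite index which satisfies the Atiyah Conjecture.

Finally, a $PD_3$-group $G$ satisfies the Bass Conjecture over $\Q$, by the method of Eckmann \cite{Ec}; see \cite{Hi}. For torsion-free linear groups this is due to Bass \cite{Ba}. We need only the following consequence.
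\begin{itemize}
\item[(B)] If $P$ is a finitely generated projective $\Q G$-module, then $\dim_\Q(P\otimes_{\Q G}\Q)$ equals the von Neumann dimension of $P$.
\end{itemize}

\section{Coends and compact cores\label{cores}}

Throughout this section $D$ is a rational $PD_3$-group with Cayley graph $\Gamma$. Fix a resolution $F_*$ of $\Q$ by finitely generated free $\Q D$-modules which begins with the chain complex of $\Gamma$. We call the translates of basis elements \textit{cells}. We assign equivariantly to each cell a finite nonempty set of vertices, which contains those assigned to the cells in its boundary.

For a subgroup $H$ and a $\Q H$-module $M$, let $H^*_c(H;M)$ be the cohomology of the $H$-equivariant cochains $F_*\to M$ which vanish off finitely many $H$-orbits of cells. Duality and Shapiro's Lemma give
\begin{equation}\label{duality}
H^i_c(H;M)=H^i(D;\Q D\otimes_{\Q H}M)\cong H_{3-i}(H;M).
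\end{equation}
The coboundary of a nontrivial almost invariant set over $H$ is nonzero in $H^1_c(H;\Q)$. Hence \textit{if $D$ has such a set over $H$, then $H_2(H;\Q)\neq0$}.

Now let $H$ be nontrivial, finitely generated and of infinite index. Let $N_r$ be the $r$-neighbourhood of $H$ in $\Gamma$, with $r$ so large that $N_r$ is connected. The components of $\Gamma-N_r$ fall into finitely many $H$-orbits. A component is \textit{deep} if it is not $H$-finite, so the union of the other components is $H$-finite. A deep component $Y$ is \textit{stable} if $Y-N_s$ has just one deep component for every $s>r$. Equivalently, whenever $\delta X$ is $H$-finite, one of $Y\cap X$ and $Y\cap X^*$ is $H$-finite. Thus a stable component contains exactly one coend of $H$.

\begin{lemma}\label{deep}
Let $Y$ be a deep component, and let $E$ be its stabiliser in $H$. Then $\delta Y$ is $E$-finite, and a subset of $Y$ is $H$-finite if and only if it is $E$-finite. Further $E$ is infinite and finitely generated.
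\end{lemma}

\begin{proof}
The edges of $\delta Y$, oriented towards $Y$, lie in finitely many $H$-orbits, and an element of $H$ which carries one to another preserves $Y$. So $\delta Y$ is $E$-finite. Any path from $Y$ to $H$ meets $\delta Y$, which gives the second statement. As $D$ has one end, $E$ is infinite.

Join two edges of $\delta Y$ if they occur in the boundary of a common $2$-cell. The restriction of the cocycle $\delta Y$ to a component of the resulting graph is again a cocycle, and so is the coboundary of a function on $D$. This function is constant on the connected sets $Y$ and $Y^*$. Thus the component is the whole of $\delta Y$, and $E$ acts freely and cocompactly on a connected locally finite graph.
\end{proof}

The next result is the algebraic core theorem of Kapovich and Kleiner \cite{KK}. We give a proof because we need rational coefficients.

\begin{proposition}\label{core}
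Suppose that $H$ is $FP_2$ over $\Q$.
\begin{enumerate}
\item If $r$ is large, every deep component of $\Gamma-N_r$ is stable.
\item If also $H$ has one end, there are at least two such components, and their stabilisers are surface groups.
\item If $H$ is a surface group, there are exactly two, and $H$ preserves each.
\end{enumerate}
\end{proposition}

\begin{proof}
By (P1), $H$ is $FP$ over $\Q$, so $H^2(H;\Q H)$ is countable. Let $F^r_*$ be spanned by the cells with no vertex in $N_r$. The complex $\varprojlim F_*/F^r_*$ consists of the chains which involve finitely many cells from each $H$-orbit. It computes the homology of $D$ with coefficients coinduced from $\Q H$, which by duality is $H^{3-*}(H;\Q H)$. Hence there is an exact sequence of $H$-modules
\[
0\to{\varprojlim}^1H_2(F_*/F^r_*)\to H^2(H;\Q H)\to\varprojlim\wt H_0(\Gamma-N_r;\Q)\to0.
\]
For a sequence of countable groups, ${\varprojlim}^1$ is zero or uncountable \cite{Gr}, so the first term vanishes. Let $\Omega_r$ be the set of deep components of $\Gamma-N_r$. The maps $\Omega_{r+1}\to\Omega_r$ are onto, and $\varprojlim H_0(\Gamma-N_r;\Q)=\varprojlim\Q\Omega_r$. As this is countable, the maps are eventually bijective, which proves 1).

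It follows that $H^2(H;\Q H)$ is the kernel of $\Q\Omega_r\to\Q$ for large $r$. If $H$ has one end, this is the only nonzero cohomology of $H$ with coefficients $\Q H$, and (P2) gives 2). If $H$ is a surface group, it is the trivial module $\Q$, which gives 3).
\end{proof}

\begin{definition}
A \textsl{half-space} is a nontrivial almost invariant subset of $D$ over a surface subgroup. In case 2) above, the stable deep components are the \textsl{boundary half-spaces} of $H$.
\end{definition}

By 3), a surface subgroup determines a half-space which is unique up to equivalence and complementation, and commensurable subgroups determine the same one.

We next give a criterion for $H$ to be $FP_2$. The use of a division ring to show that a projective module is finitely generated is taken from Jaikin-Zapirain and Linton \cite{JL}. If $H$ has $d$ generators, then by (P1) there is an exact sequence of right modules
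\[
0\to P\to(\Q H)^d\to\Q H\to\Q\to0
\]
in which $P$ is projective.

\begin{lemma}\label{count}
Let $G$ be a torsion-free group which satisfies the Atiyah Conjecture. Let $\psi:H\to G$ be a homomorphism which is nontrivial on the stabiliser of every deep component of every $\Gamma-N_r$. Then $P\otimes_{\Q H}\Q G$ is finitely generated, and has von Neumann dimension at most $d-1$.
\end{lemma}

\begin{proof}
Write $\cD$ for $\cD(G)$. We claim that $H^1_c(H;\cD)\to H^1(H;\cD)$ is injective. An element of the kernel is represented by $\delta u$, where $u:D\to\cD$ is $H$-equivariant and is constant on each component of some $\Gamma-N_r$. The value of $u$ on a deep component is fixed by a nontrivial element of $G$, and so is zero. Thus $u$ has $H$-finite support, proving the claim.

The involution shows that $H^1(H;\cD)$ and $H_1(H;\cD)$ have the same dimension $b$. By (\ref{duality}) and the claim, the kernel $H_2(H;\cD)$ of $P\otimes\cD\to\cD^d$ has dimension at most $b$. The image has dimension $d-1-b$. Hence $P\otimes\cD$ has dimension at most $d-1$.

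Now $P'=P\otimes_{\Q H}\Q G$ is a summand of a free $\Q G$-module. Finitely many elements of $P'$ span $P\otimes\cD$, and they involve finitely many coordinates. Any other coordinate vanishes on $P\otimes\cD$, and hence on $P'$. So $P'$ is a retract of a finitely generated free module.
\end{proof}

Taking $\psi$ to be the identity and using Lemma \ref{deep}, we obtain the following.

\begin{corollary}\label{FP2}
If $H$ satisfies the Atiyah Conjecture, and in particular if $H$ is locally indicable, then $H$ is $FP_2$ over $\Q$.
\end{corollary}

The next result is what allows us to control the drilled group. The appeal to (B) follows the treatment of $PD_2$-groups by Eckmann and Linnell \cite{EL}.

\begin{proposition}\label{indicable}
Let $G$ be a torsion-free group which satisfies the Atiyah Conjecture and (B). Let $H$ be a nontrivial finitely generated subgroup of infinite index in $D$, and suppose that there is a homomorphism $\psi:H\to G$ with locally indicable kernel. Then $H$ maps onto $\Z$.
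\end{proposition}

\begin{proof}
If Lemma \ref{count} applies, then (B) shows that $P\otimes_{\Q H}\Q$ has dimension at most $d-1$. Thus $H_1(H;\Q)$, which is the cokernel of $P\otimes_{\Q H}\Q\to\Q^d$, is nonzero.

Otherwise some deep component $Y_0$ has stabiliser $E_0$ contained in $\ker\psi$. By Lemma \ref{deep} and Corollary \ref{FP2}, $E_0$ is $FP_2$ over $\Q$. So $Y_0$ contains a stable deep component for $E_0$. Subsets of $Y_0$ are $E_0$-finite exactly when they are $H$-finite, so $Y_0$ also contains a stable deep component $Y$ for $H$. The stabiliser $E$ of $Y$ lies in $E_0$, and is infinite and finitely generated. Hence there is a nonzero homomorphism $\theta:E\to\Q$.

Choose $u:Y\to\Q$ with $u(ey)=u(y)+\theta(e)$. Extend $\delta u$ to an $H$-invariant $1$-cochain $c$ which is zero away from the translates of $Y$. Then $\delta c$ has $H$-finite support. Suppose that $H_1(H;\Q)=0$. Then $H^2_c(H;\Q)=0$ by (\ref{duality}), so we can change $c$ on an $H$-finite set to make it a cocycle. As $H^1(H;\Q)=0$, this cocycle is $\delta w$ for an $H$-invariant function $w$. Thus for large $s$, the function $u-w$ is constant on the unique deep component of $Y-N_s$. This component is $E$-invariant, so $\theta=0$, a contradiction.
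\end{proof}

\section{Regular neighbourhoods of surfaces\label{regnbhd}}

In this section and the next, $D$ is a locally indicable rational $PD_3$-group. Thus every one-ended finitely generated subgroup of infinite index has boundary half-spaces. We first recall that, as in \cite{SS1}, all crossing of half-spaces is strong.

\begin{lemma}\label{strong}
Let $X$ and $Y$ be half-spaces over $S$ and $R$. Then $S\cap Y^*$ is $R$-finite if and only if $X\le Y$ or $X^*\le Y$. Hence $X$ crosses $Y$ if and only if neither $S\cap Y$ nor $S\cap Y^*$ is $R$-finite. In this case $S\cap R$ is infinite.
\end{lemma}

\begin{proof}
If $X\le Y$ or $X^*\le Y$, then $S$ lies in a bounded neighbourhood of $Y$, so $S\cap Y^*$ is $R$-finite. Conversely, if $S\cap Y^*$ is $R$-finite, then $X\cap Y^*$ has $R$-finite coboundary. By stability, one of $X\cap Y^*$ and $X^*\cap Y^*$ is $R$-finite. Finally, the coboundary of $S\cap Y$ in a Cayley graph of $S$ is $(S\cap R)$-finite, and $S$ has one end.
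\end{proof}

In particular, let $T$ be a minimal $D$-tree whose edge stabilisers are surface groups. Then $X$ crosses $Z_e$ if and only if $S$ fixes no vertex and $e$ lies in the minimal subtree of $S$.

Let $\cP$ be a family of half-spaces closed under complementation. Form a graph whose vertices are the pairs $\{X,X^*\}$, joining two pairs if they cross. Following \cite{SS2}, its components are called \textit{cross-connected components} (CCC's). The next lemma is a form of the enclosing property of the regular neighbourhoods in \cite{SS2}.

\begin{lemma}\label{enclose}
Let $\cC$ be a CCC, let $V$ be a subgroup of $D$ which preserves $\cC$, and let $Y$ be a half-space which crosses no member of $\cC$. Then $V$ lies in a bounded neighbourhood of $Y$ or of $Y^*$. Hence $Y$ crosses no half-space over a subgroup of $V$.
\end{lemma}

\begin{proof}
Let $Y$ be over $R$, and fix $X\in\cC$, over $S$. If $\cC$ consists only of $X$ and $X^*$, then $V$ preserves $\delta X$. So $V$ is $S$-finite, and Lemma \ref{strong} applies.

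Otherwise every member of $\cC$ is crossed by another, so none of their surface groups is commensurable with $R$. Thus none of these groups is $R$-finite, and each lies in a bounded neighbourhood of exactly one of $Y$ and $Y^*$. Two members which cross choose the same side, because $X_1\le Y$ and $X_2\le Y^*$ imply $X_1\le X_2^*$. So we may assume that, for every $v\in V$, the set $vS\cap Y^*$ is $R$-finite while $vS$ is not.

If $v\in V\cap Y^*$, it follows that $vS$ meets both $Y$ and $Y^*$. As $S$ is finitely generated, $vS$ then passes within a fixed distance of $R$. Hence $V\cap Y^*$ lies in finitely many double cosets $Rv_jS$ with $v_j\in V$. It therefore lies in the union of the $R$-finite sets $R(v_jS\cap Y^*)$. The last statement follows from Lemma \ref{strong}.
\end{proof}

\begin{proposition}\label{boundary}
Let $K$ be a subgroup of $D$. Let $\cP$ consist of finitely many $K$-orbits of half-spaces over subgroups of $K$, and let $V$ be the stabiliser in $K$ of a CCC $\cC$ of $\cP$. Then $V$ is finitely generated and has one end. If $V$ has infinite index in $D$, its boundary half-spaces cross no member of $\cP$.
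\end{proposition}

\begin{proof}
By Theorem \ref{SS}, $V$ acts on the connected graph $\cC$ with finitely many orbits of vertices and edges. Each vertex stabiliser contains a surface group with finite index, so $V$ is finitely generated. If $V$ acts on a tree with finite edge stabilisers, each of these surface groups fixes a unique vertex. By Lemma \ref{strong}, crossing members give the same vertex, so $V$ fixes this vertex. Thus $V$ has one end, by Stallings' theorem.

Let $Y$ be a boundary half-space of $V$. The surface group of a member of $\cC$ lies in $V\subset Y^*$, so this member does not cross $Y$. Any other member of $\cP$ crosses nothing in $\cC$, and so does not cross $Y$ by Lemma \ref{enclose}.
\end{proof}

\section{Splittings dual to a homomorphism\label{dual}}

In topology, a homomorphism to $\Z$ is dual to an embedded incompressible surface. Here is the analogue which we need. The involution in the statement will be the reflection of a double.

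\begin{proposition}\label{tree}
Let $D^+=D\rtimes\langle\rho\rangle$, where $\rho$ has order $2$, and let $\varphi:D^+\to\Z$ be onto. Let $g_1,\ldots,g_n$ be elements of $D$ on which $\varphi$ is nonzero. Then $D^+$ acts minimally on a tree so that each $g_i$ is hyperbolic, and the stabiliser in $D$ of each edge is a surface group.
\end{proposition}

\begin{proof}
We let $D^+$ act on the set $D=D^+/\langle\rho\rangle$. Put $K^+=\ker\varphi$ and $K=K^+\cap D$, and choose $t\in D$ with $\varphi(t)=1$. An \textit{upward ray} is a sequence in $D$ with steps of bounded length along which $\varphi\to+\infty$. Downward rays are defined similarly. If $X$ is a half-space over a subgroup of $K$, then $\varphi$ is bounded on $\delta X$. So any such ray $\xi$ is eventually in $X$ or in $X^*$, and we write $\xi\in X$ or $\xi\in X^*$. If $X\le Y$ are two such half-spaces and $\xi\in X$, then $\xi\in Y$.

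\textit{Step 1. There are half-spaces $X_1,\ldots,X_k$ over subgroups $S_1,\ldots,S_k$ of $K$, such that any upward ray $\xi$ and downward ray $\eta$ are separated by a $K$-translate of one of them.}

Let $a$ be the characteristic function of $\{\varphi>0\}$. The class of $\delta a$ in $H^1_c(K;\Q)\cong H_2(K;\Q)$ comes from a finitely generated subgroup of $K$. Hence it is a sum of classes which come from the one-ended free factors $C_j$ of this subgroup. Under (\ref{duality}), the map induced by $C_j\subset K$ is summation over translates. Thus
\[
\delta a=\delta w+\sum_j\ \sum_{x\in K/C_j}x\,\delta u_j,
\]
where $w$ has $K$-finite support, and each $\delta u_j$ is $C_j$-invariant with $C_j$-finite support. Sum this equation along a path from $\eta$ to $\xi$. Only finitely many terms contribute, and the left side gives $1$. So some $xu_j$ takes different eventual values on $\xi$ and $\eta$. Therefore $x^{-1}\xi$ and $x^{-1}\eta$ lie in different boundary half-spaces of $C_j$. These half-spaces form finitely many $C_j$-orbits, which completes the step.

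Now choose a $\rho$-invariant generating set of $D$ which contains $t$ and generators of each $S_i$. Choose $c$ so that $|\varphi|\le c$ at the endpoints of all edges of the $\delta X_i$. Let $\cP_0$ consist of the $K^+$-translates of the $X_i$ and $X_i^*$. Put $\cP_j=t^j\cP_0$, and let $\cP$ be the union of the $\cP_j$ for $-c\le j\le0$. Call a half-space \textit{good} if
\begin{enumerate}
\item[(i)] it crosses no member of any $\cP_j$ with $j\le0$, and
\item[(ii)] it is over a subgroup of $K$ which preserves some CCC of $\cP$.
\end{enumerate}
The set of good half-spaces is $K^+$-invariant. If $Y$ and $Y'$ are good and $l\ge0$, then $Y$ crosses no member of $t^{-l}\cP$. So $Y$ does not cross $t^{-l}Y'$, by Lemma \ref{enclose}. Hence no two $D^+$-translates of good half-spaces cross.

\textit{Step 2. Any upward ray $\xi$ and downward ray $\eta$ are separated by a good half-space.}

Let $\mathcal{A}$ be the set of $X\in\cP$ with $\xi\in X$ and $\eta\in X^*$. It is nonempty by Step 1. It is finite, because a path from $\eta$ to $\xi$ has finitely many edges in any bounded range of $\varphi$, and each edge lies in finitely many $\delta X$. For $X\in\mathcal{A}$, consider the stabiliser in $K$ of the CCC of $X$, and let $Y_X$ be its boundary half-space which contains $\xi$. By stability and Lemma \ref{deep}, $Y_X\le X$. Let $Y$ be minimal among the $Y_X$ with respect to $\le$. Then $Y$ separates $\xi$ from $\eta$ and satisfies (ii). It crosses no member of $\cP$, by Proposition \ref{boundary}.

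Suppose that $Y$ crosses a member $gX_i$ of $\cP_j$, where $j<-c$. Let $O$ be the image under $g$ of the subset $S_i$ of $D$. Then $O$ is connected, $\varphi=j$ on $O$, and by Lemma \ref{strong} $O$ has points arbitrarily deep in both $Y$ and $Y^*$. Pick $x\in O$, and let $\eta'$ be the downward ray $x,xt^{-1},xt^{-2},\ldots$. By Step 1, there is $X\in\cP_0$ with $\xi\in X$ and $\eta'\in X^*$. The connected set $O\cup\eta'$ does not meet $\delta X$, so $O\subset X^*$. Thus neither $X^*\cap Y$ nor $X^*\cap Y^*$ is small. Nor is $X\cap Y$, which contains $\xi$. As $X$ does not cross $Y$, we have $X\le Y$. It follows that $X\in\mathcal{A}$ and $Y_X\le X\le Y$. By minimality $Y\le X$, which is impossible as $X^*\cap Y$ is not small. So $Y$ is good.

Finally, apply Step 2 to the two rays formed by the powers of each $g_i$. Pull the resulting half-spaces back to $D^+$ and apply Theorem \ref{SS}. Each $g_i$ is hyperbolic, as its powers go arbitrarily deep into both sides of some $Z_e$. An edge stabiliser in $D$ is torsion-free, is commensurable with a surface group and has nonzero second rational homology. So it is a surface group.
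\end{proof}

\section{Locally indicable pairs\label{pairs}}

\begin{theorem}\label{haken}
Let $(B,\cS)$ be a rational $PD_3$-pair with $B$ locally indicable. Then $B$ is the fundamental group of a compact aspherical $3$-manifold whose boundary components are incompressible and carry the members of $\cS$.
\end{theorem}

The proof occupies this section. Let $D^+$ be obtained from $B$ by amalgamating $S\times\Z/2$ along $S$, for each $S\in\cS$. The kernel $D$ of the natural map $D^+\to\Z/2$ is the double of $B$, and so is a rational $PD_3$-group. The retraction $D\to B$ has free kernel, so $D$ is locally indicable.

Let $T_0$ be the $D$-tree of the double, and let $b$ be a vertex with stabiliser $B$. We call the edges of $T_0$ \textit{mirrors}. For each mirror $m$, there is an involution $\rho_m\in D^+$ whose only fixed point in $T_0$ is the midpoint of $m$. The centraliser of $\rho_m$ in $D$ is the stabiliser $D_m$ of $m$.

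We say that $(B,\cS)$ is \textit{simple} if every surface group over which $B$ splits relative to $\cS$ is commensurable with a conjugate of a member of $\cS$. The following reduction is the usual Haken finiteness argument, in the form due to Dunwoody.

\begin{lemma}
It suffices to prove Theorem \ref{haken} for simple pairs.
\end{lemma}

\begin{proof}
If $(B,\cS)$ is not simple, split it over a surface group which shows this, and continue with the resulting pairs, using (P3). We obtain successive minimal refinements of $T_0$. At each stage the new edge group is not commensurable with the stabiliser of any old edge. For otherwise a subgroup of finite index would fix an edge incident to the vertex being split.

We claim that the process stops. Let $D$ act freely and cocompactly on a connected simplicial $2$-complex $L$ with $H_1(L;\Q)=0$. Map $L$ equivariantly to one of our trees, so that the preimage of the midpoints of the edges is a union of disjoint two-sided tracks. For each edge $e$, the nonzero class of $\delta Z_e$ in $H_2(D_e;\Q)$ is a sum of classes which come from the stabilisers of tracks above $e$. So one of these stabilisers has finite index in $D_e$. Parallel tracks have the same stabiliser, and there is a bound on the number of disjoint non-parallel tracks in $D\backslash L$ \cite{Du}. This proves the claim.

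Thus $B$ is a finite graph of simple pairs. If these come from manifolds, we can glue the manifolds together, as every isomorphism of surface groups is induced by a homeomorphism.
\end{proof}

Now assume that $(B,\cS)$ is simple. By duality, the image of $H^1(B;\Q)$ in $\bigoplus_{S\in\cS}H^1(S;\Q)$ is its own orthogonal complement for the cup product. So it projects nontrivially to each summand. Hence there is a surjection $\varphi:B\to\Z$ which is nonzero on every member of $\cS$. Extend $\varphi$ to $D^+$ by the retraction. Proposition \ref{tree} gives a minimal $D^+$-tree $T$ in which no $D_m$ fixes a vertex. We say that an edge $e$ of $T$ \textit{crosses} a mirror $m$ if $Z_e$ crosses $Z_m$. This holds if and only if $e$ lies in the minimal subtree of $D_m$, and also if and only if $m$ lies in the minimal subtree of $D_e$.

\begin{lemma}\label{twotrees}
\begin{enumerate}
\item If $e$ crosses $m$, then $D_e\cap D_m$ is infinite cyclic.
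\item The stabiliser in $B$ of any vertex of $T$ is locally free.
\end{enumerate}
\end{lemma}

\begin{proof}
1) The intersection is infinite by Lemma \ref{strong}, and has infinite index in $D_e$. So we may assume that $D_e$ has genus at least $2$. The involution $\rho_m$ commutes with $D_m$, so it fixes pointwise the axis in $T$ of each hyperbolic element of $D_m$. Thus it fixes $e$ and normalises $D_e$. It induces a homeomorphism of order at most $2$ of the circle at infinity of $D_e$. If $D_e\cap D_m$ were not cyclic, this homeomorphism would have infinitely many fixed points, and so would be the identity. Then $\rho_m$ would centralise $D_e$, giving $D_e\subset D_m$, a contradiction.

2) Otherwise this stabiliser contains a one-ended finitely generated subgroup, and hence contains a surface group by Proposition \ref{core}. Let $X$ be a half-space over this surface group. No translate of $X$ crosses any of the half-spaces $Z$ associated to $T$ or $T_0$. Let $\cC$ be the CCC of $X$ among its $D$-translates, and let $V$ be its stabiliser. By Lemma \ref{enclose}, $V$ lies near one side of each $Z$, and so has infinite index. Let $Y$ be a boundary half-space of $V$, over $R$. By Lemma \ref{enclose}, $Y$ crosses no $Z$. By Proposition \ref{boundary}, $Y$ crosses no translate of $X$. A further application of Lemma \ref{enclose} shows that $Y$ crosses no translate of itself. So $Y$ determines a minimal $D$-tree $T'$, in which every $D_m$ fixes a vertex.

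We claim that $R$ is commensurable with some $D_m$. If each vertex group of $T_0$ fixes a vertex of $T'$, there is an equivariant map of $T_0$ onto $T'$. Then some $D_m$ fixes an edge of $T'$, and the claim follows. Otherwise some vertex group of $T_0$ splits, relative to its boundary, over a subgroup $J$ of an edge group of $T'$. Then $D$ splits over $J$, so $H_2(J;\Q)\ne0$ and $J$ has finite index in that edge group. Now the claim follows as our pair is simple.

Thus $Y$ is equivalent to some $Z_m$ or $Z_m^*$. But every mirror crosses an edge of $T$, whereas $Y$ crosses no $Z$. This contradiction proves 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{haken}]
Let $\Sigma_m$ and $\Sigma_e$ be closed surfaces with fundamental groups $D_m$ and $D_e$. A minimal action of a surface group on a tree with cyclic edge stabilisers is dual to a family of disjoint essential simple closed curves, some of which may be parallel. (This is clear for the torus. For the other surfaces, see section 5.1 of \cite{GL}.) So each crossing pair $(e,m)$ determines a curve $\lambda_{e,m}$ on $\Sigma_e$ and a curve $\lambda_{m,e}$ on $\Sigma_m$, both carrying $D_e\cap D_m$.

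Let $\Sigma$ be the disjoint union of the $\Sigma_m$, one for each $B$-orbit of mirrors at $b$. For each $B$-orbit of edges $e$ which cross a mirror at $b$, cut $\Sigma_e$ along its curves, and let $F_e$ be the piece corresponding to $b$. Thus $\pi_1(F_e)=B\cap D_e$. The curves on $\Sigma$ and the boundary circles of the $F_e$ are both indexed by the $B$-orbits of crossing pairs $(e,m)$ with $m$ at $b$. We form a compact $3$-manifold $N_0$ by attaching each $F_e\times I$ to $\Sigma\times[0,1]$ along annular neighbourhoods of these curves in $\Sigma\times\{1\}$. The factor $I$ is attached in the direction of $e$.

We check that $N_0$ is orientable. Orient the edges of $T$ and $T_0$ invariantly under $D$, with the mirrors at $b$ pointing away from $b$. The two trees define classes $c$ and $c_0$ in the first cohomology of $D$, with coefficients in the permutation modules on their edges. By (\ref{duality}), $c$ is dual to a sum $\sum q_e[\Sigma_e]$ and $c_0$ to a sum $\sum q_m[\Sigma_m]$, with all coefficients nonzero. Orient the surfaces to make these coefficients positive. The class $c_0\cup c=-c\cup c_0$ is dual to an element of $\bigoplus H_1(D_e\cap D_m;\Q)$. Computing this element in both ways gives $q_e[\lambda_{e,m}]=-q_m[\lambda_{m,e}]$. So the two orientations of each curve are related by the same sign for all pairs $(e,m)$, as required.

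Let $T_B$ be the minimal subtree of $B$ in $T$, and let $\mathcal{X}$ be a corresponding graph of aspherical spaces, with the $F_e$ among its edge spaces. We can map $\Sigma$ to $\mathcal{X}$ as a map of graphs of spaces, so as to induce the inclusions of the members of $\cS$. This extends to a map $N_0\to\mathcal{X}$ which is the identity on each $F_e\times I$. Each component of $\partial N_0$, other than those of $\Sigma\times\{0\}$, is sent into a vertex space. By Lemma \ref{twotrees}, its fundamental group has free image. A map from a closed orientable surface to a graph extends over some handlebody, as one sees by attaching discs along the preimages of the midpoints of the edges. So we can cap off these components with handlebodies. We obtain an orientable manifold $N$, with $\partial N=\Sigma$, and a map $N\to\mathcal{X}$.

Let $N'$ be a component of $N$, and let $B'$ be the image of $\pi_1(N')$. Let $\mathcal{X}'$ be the corresponding cover of $\mathcal{X}$, and let $\Sigma'$ be the induced cover of $\Sigma$. Lifting $N'$, we see that $\partial N'$ gives a nonzero element of the kernel of $H_2(\Sigma';\Q)\to H_2(\mathcal{X}';\Q)$. By duality, this kernel is a quotient of $H^0(B;\Q[B/B'])$. Hence $B'$ has finite index, and the kernel is spanned by the transfer of the boundary class, which involves every component of $\Sigma'$. So $\partial N'=\Sigma'$. It follows that $B'=B$ and that $N$ is connected.

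The surfaces $F_e$ cut $N$ into handlebodies. Let $T_N$ be the dual tree, and let $Q$ be the kernel of $\pi_1(N)\to B$. The map $Q\backslash T_N\to T_B$ is injective on edges, as $\pi_1(F_e)$ is the full stabiliser of $e$ in $B$. It is onto, as $T_B$ is minimal. Since $Q\backslash T_N$ is connected and $T_B$ is a tree, it is an isomorphism. Thus there is one handlebody $N_v$ for each vertex $v$ of $B\backslash T_B$, and $\pi_1(N_v)$ maps onto the vertex group $B_v$. Hence $B_v$ is free of finite rank, and $\chi(N_v)\le\chi(B_v)$. But duality gives
\[
\sum\chi(N_v)-\sum\chi(F_e)=\chi(N)=\tfrac12\chi(\Sigma)=\chi(B)=\sum\chi(B_v)-\sum\chi(F_e).
\]
So $\pi_1(N_v)$ and $B_v$ have the same rank, and the map between them is an isomorphism. Therefore $\pi_1(N)\cong B$. Finally $N$ is aspherical, being a union of handlebodies along $\pi_1$-injective aspherical surfaces.
\end{proof}

\section{Drilling: the local model\label{model}}

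In this section and the next, $G$ is a finitely presented orientable $PD_3$-group over $\Z$, and $M$ is a $K(G,1)$ with finitely many cells in each dimension. We write $M_H$ for the cover with fundamental group $H$. All our complexes will have locally finite skeleta. A subcomplex is \textit{cofinite} if it omits finitely many cells of each dimension, and a map or homotopy is \textit{proper} if it is so on each skeleton. We write $H^*_c$ for the cohomology of finitely supported cellular cochains, and $H^*_\infty$ for that of all cochains modulo these.

The following result says that a torus boundary can be inserted into $M_C$ by changing it in a bounded region. In the manifold case, $V$ would be the complement of an open solid torus about the core of $M_C$.

\begin{proposition}\label{local}
Let $C$ be an infinite cyclic subgroup of $G$ which meets a surface subgroup $S$ nontrivially. Then there is a complex $V$, containing a torus $T$ with $\pi_1(T)=\langle\mu\rangle\times C$, such that the following conditions hold.
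\begin{enumerate}
\item The inclusion of $T$ in $V$ is a homotopy equivalence.
\item $V$ and $M_C$ have a common connected cofinite subcomplex $U$, and the two resulting homomorphisms $\pi_1(U)\to C$ agree.
\item For the universal covers, $H^*_c(\wt V,\wt T;\Z)$ is $\Z$, concentrated in degree $3$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: inserting a surface.} This step follows \cite{KK}. Let $r:M_S\to\Sigma$ be a homotopy equivalence to a closed surface. A half-space over $S$ divides the vertices of $M_S$ into two sets, and the subcomplexes $O_1$ and $O_2$ which they span have cofinite union $O$. Choose a finite connected subcomplex $F$ of the $2$-skeleton which carries $S$ and contains all the cells of dimension at most $2$ outside $O$. Let $E_i^0$ be the union of $O_i\cup F$ with the mapping cylinder of $r|F$. Each $E^0_i$ retracts to $\Sigma$. By van Kampen's theorem $\pi_1(E^0_1)*_S\pi_1(E^0_2)=S$, so $\pi_1(E_i^0)=S$.

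Over $\Z S$, the chain complexes of $M_S$ and of $(M_S,O)$ are of finite type, meaning that they are homotopy equivalent to complexes of finitely generated projective modules. Hence the same holds for $O$, for its summand $O_i$, and for $E_i^0$. The lowest nonzero reduced homology group of the universal cover is therefore finitely generated over $\Z S$, and this remains true after attaching finitely many cells. So we can enlarge $E^0_i$ to a complex $E_i$ which deformation retracts to $\Sigma$, adding finitely many cells in each dimension. Put
\[
Y=E_1\cup(\Sigma\times[1,2])\cup E_2 .
\]
Then $Y$ and $M_S$ are aspherical, and are homotopy equivalent relative to $O$. In particular they are properly homotopy equivalent.

Thus $H^*_c(\wt Y)=H^*(G;\Z G)$ is $\Z$, in degree $3$. Translating by $G$, we can represent a generator by a cocycle supported deep inside either side. So the restriction to $H^*_c(\wt E_1)\oplus H^*_c(\wt E_2)$ is zero. In the Mayer--Vietoris sequence, $H^2_c(\wt\Sigma)\to H^3_c(\wt Y)$ is therefore onto, and so is an isomorphism. It follows that
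\begin{equation}\label{halfspace}
H^*_c(\wt E_1)=H^*_c(\wt E_2)=0.
\end{equation}

\textit{Step 2: removing a solid torus.} Let $g$ generate $C\cap S$. We use a subscript $g$ for covers corresponding to $\langle g\rangle$. Step 1 gives a proper homotopy equivalence $f:M_g\to Y_g$, with inverse $k$ say. The surface $\Sigma_g$ is an open annulus. Let $V'$ be obtained from $Y_g$ by removing an open solid torus about the core of $\Sigma_g\times\{3/2\}$. Let $T'$ be its boundary, and $\mu$ its meridian. Then $V'$ deformation retracts to $T'$. The universal cover of $V'$ is a contractible $3$-manifold $\Xi$, with a copy of $\wt E_1$ or $\wt E_2$ attached along each boundary plane other than $\wt T'$. By (\ref{halfspace}),
\begin{equation}\label{modelcohomology}
H^*_c(\wt V',\wt T')=H^*_c(\Xi,\partial\Xi)=H_{3-*}(\Xi).
\end{equation}
The complex $V'$ differs from $M_g$ along the whole of $\Sigma_g$, and $g$ may be a proper power in $C$. The remaining steps correct these two defects.

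\textit{Step 3: the local coefficients.} By duality $H^1_c(M_C)=H^1_c(M_g)=0$, so both complexes have one end. Choose a connected cofinite subcomplex $U$ of $M_C$ whose preimage $U_g$ in $M_g$ is sent by $f$ into $V'$. Choose $\lambda\in H^1(V';\Z)$ with $\lambda(\mu)=1$. For $H=C$ or $\langle g\rangle$, we have an exact sequence
\[
H^1(H)\to H^1_\infty(M_H)\to H^2_c(M_H)\to0.
\]
The map $H^2_c(M_C)\to H^2_c(M_g)$ is dual to the transfer $H_1(C)\to H_1(\langle g\rangle)$, which is an isomorphism. So, after shrinking $U$ and changing $\lambda$ by an element of $H^1(\langle g\rangle)$, we may assume that $f^*\lambda$ comes from $H^1(U)$. This class and the map to $C$ give a homomorphism from $\pi_1(U)$ to $A=\langle\mu\rangle\times C$. Its restriction to $\pi_1(U_g)$ is $f_*$, where $\lambda$ is used to identify $\pi_1(V')$ with $A_g=\langle\mu\rangle\times\langle g\rangle$.

Join $U$ by an arc to a torus $T$ with fundamental group $A$, and call the result $U^+$. Let $\widehat U$ be the cover determined by the surjection $\pi_1(U^+)\to A$. Extend $f$ over the finitely many new cells of $A_g\backslash\widehat U$, and lift it to $\widehat f:\widehat U\to\wt V'$.

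\textit{Step 4: finitely many cells suffice.} Fix $n\geq3$, and restrict all maps to $n$-skeleta. On a cofinite subcomplex of $V'$, the map $k$ takes values in $U_g$ and the homotopy $fk\simeq1$ stays in $V'$. There $k$ lifts to an $A_g$-equivariant map $\widehat k$ into $\widehat U$. Similarly, over a connected cofinite subcomplex of $U_g$, the homotopy $kf\simeq1$ lifts to a homotopy from $\widehat k\widehat f$ to a covering translation. We may take this translation to be the identity.

Choose a finite connected subcomplex $L$ of $U^+$ which contains $T$. Take it so large that its preimage $\widehat L$ contains the cells on which the lifted homotopy is undefined, their images under $\widehat k\widehat f$ where these are defined, and the images and tracks of the frontiers of the two cofinite subcomplexes. After collapsing $\widehat L$ to a point, both $\widehat k$ and the homotopy extend by constants. Hence the quotient map $\widehat U\to\widehat U/\widehat L$ factors up to homotopy, on the $n$-skeleton, through the $n$-skeleton of the contractible complex $\wt V'$. So it is trivial on $\pi_1$, and on $H_i$ for $0<i<n$.

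As $\widehat L$ is connected, the kernel of $\pi_1(U^+)\to A$ is therefore normally generated by the kernel of $\pi_1(L)\to A$, and so by finitely many elements. Also $H_i(\widehat U)$ is a quotient of $H_i(\widehat L)$ for $i<n$. As $n$ was arbitrary, all the homology groups of $\widehat U$ are finitely generated over the Noetherian ring $\Z A$. This remains true after attaching finitely many cells to $U^+$. So we can enlarge $U^+$ to a $K(A,1)$, which we call $V$, by adding finitely many cells in each dimension. Conditions 1) and 2) hold.

Let $(V_g,T_g)$ be the finite cover with group $A_g$. The map $f|U_g$ extends to a homotopy equivalence $(V_g,T_g)\to(V',T')$, which is a proper homotopy equivalence near infinity. With coefficients $\Z A_g$, it induces isomorphisms on $H^*$ and on $H^*_\infty$, and hence on $H^*_c$ by the Five Lemma. Now (\ref{modelcohomology}) gives 3).
\end{proof}

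\section{Drilling: duality\label{drilling}}

We now transplant the model into a finite cover of $M$. For hyperbolic groups with boundary $S^2$, a drilling construction which uses the geometry of the boundary was given by Groves, Ha\"issinsky, Manning, Osajda, Sisto and Walsh \cite{Drill}. Here we use instead the fact that a chain contraction moves cells by only a bounded amount.

\begin{proposition}\label{drill}
In the situation of Proposition \ref{local}, suppose that $C$ is separable in $G$. Then there is a subgroup $G'$ of finite index which contains $C$, and a finite connected complex $W$ which contains $T$, such that the following conditions hold.
\begin{enumerate}
\item The quotient of $\Pi=\pi_1(W)$ by the normal closure of $\mu$ is $G'$, by an isomorphism which is the identity on $C$.
\item For $0\le i\le3$ and every $\Z\Pi$-module $\mathcal{M}$, cap product with a relative $3$-cycle gives an isomorphism $H^{3-i}(W,T;\mathcal{M})\cong H_i(W;\mathcal{M})$.
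\end{enumerate}
\end{proposition}

\begin{proof}
Choose a cellular approximation to the diagonal of $M$, by a homotopy which carries each subcomplex $L$ into $L\times L$. It lifts to all covers, restricts to $U$, and extends over $V$ with the same property. So a locally finite relative $3$-cycle defines a cap product from finite relative cochains to chains in any cover. We denote the mapping cone of this chain map by $\mathcal{E}$. Thus $\mathcal{E}_i=C_i\oplus C_c^{4-i}$ has a basis indexed by cells. We will use only the degrees $-1\le i\le5$. These involve cells of dimension at most $5$, and the differential $\partial$ of a basis element is determined by the cells and the cycle within a bounded distance of it.

Let $z$ be a fundamental cycle of $M$. Then $\mathcal{E}(\wt M)$ is an acyclic complex of free $\Z G$-modules. As $\Z G$ has finite global dimension, it has an equivariant contraction $h$.

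Lift $z$ to $M_C$ and restrict it to $U$. Its boundary is finite and $H_2(V,T)=0$, so it differs by a finite chain from a locally finite cycle $z'$ of $(V,T)$. Any loop in a ball of $\wt M$ contracts in a ball whose radius depends only on the first radius. So balls of a given radius which are far from the axis of $C$ lift to $\wt V$. In particular, we can lift a translate of a finite $3$-cocycle whose value on $z$ is $1$. Thus cap product with $z'$ maps $H^3_c(\wt V,\wt T)$ onto $H_0(\wt V)$. By Proposition \ref{local}, $\mathcal{E}(\wt V)$ is acyclic, and so it has a $\Z A$-linear contraction $h'$.

As $C$ is separable, we can choose $G'\supset C$ of finite index so that a ball of any prescribed radius in the $5$-skeleton of $M_C$ maps isomorphically onto a ball in the $5$-skeleton of $M_{G'}$. Form $W$ from the latter by making, inside this ball, the change which turns the $5$-skeleton of $M_C$ into that of $V$. The cycles $z$ and $z'$ together give a relative cycle of $(W,T)$. Any given finite subcomplex of the $5$-skeleton of $V$ appears in $W$, together with its neighbouring cells, once the radius is large enough. We will impose finitely many requirements of this kind.

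By the lifting property above, $h$ lifts to all the basis elements of $\mathcal{E}(\wt W)$ which are more than a fixed distance from the region where the complex or the cycle was changed. Extend this lift by zero to a $\Z\Pi$-linear map $h_1$, and put $e=1-\partial h_1-h_1\partial$. In degrees $0$ to $4$, the map $e$ vanishes on the basis elements beyond a further fixed distance. So its image lies above a finite subcomplex $L_0$ of $V$ which does not depend on $G'$.

Choose a finite connected subcomplex $L_1\supset L_0\cup T$ of $V$ such that, for each basis element $\sigma$ above $L_0$ in these degrees, the whole calculation $\partial h'\sigma+h'\partial\sigma=\sigma$ takes place above $L_1$. As $\pi_1(V)=A$, there is a finite subcomplex $L_2\supset L_1$ in which the kernel of $\pi_1(L_1)\to A$ dies. We require $L_2$ to appear in $W$. Then $\pi_1(L_1)\to\Pi$ factors through $A$. Hence the part of $\mathcal{E}(\wt W)$ above $L_1$ is obtained from the corresponding part of $\mathcal{E}(\wt V)$ by extension of scalars. So $h'$ yields a $\Z\Pi$-linear map $h_2$ with $\partial h_2+h_2\partial=1$ above $L_0$.

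Now let $x$ be a cycle of $\mathcal{E}(\wt W)\otimes_{\Z\Pi}\mathcal{M}$ of degree between $0$ and $4$. Then $x$ is homologous to the cycle $e(x)$, which lies above $L_0$ and so equals $\partial h_2e(x)$. Thus the cone has no homology in these degrees, which proves 2).

For 1), attach a solid torus with meridian $\mu$ to $V$ along $T$. The result is a $K(C,1)$, and so is homotopy equivalent to $M_C$ relative to $U$. The two maps on the $2$-skeleta, and the two homotopies on the $1$-skeleta, differ from the identity only on finitely many cells. If our ball is large enough, they transplant to show that $W$, with this solid torus attached, has the same fundamental group as $M_{G'}$.
\end{proof}

Let $K_1$ be the normal closure of $\mu$ in $\Pi$. Let $R$ be generated by all those finitely generated subgroups of $K_1$ which have finite abelianisation. Then $R$ is normal in $\Pi$. Every finite subset of $R$ lies in one such subgroup, so $H_1(R;\Q)=0$. We put $B=\Pi/R$ and $K=K_1/R$. Thus $K$ is the normal closure of $\mu$ in $B$, and $B/K=G'$.

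\begin{proposition}\label{rational}
The group $K$ is locally indicable, $A=\pi_1(T)$ embeds in $B$, and $(B,\{A\})$ is a rational $PD_3$-pair.
\end{proposition}

\begin{proof}
Suppose that $x_1,\ldots,x_n\in K_1$ generate a subgroup of $K$ with finite abelianisation. Then a nonzero power of each $x_i$ is the product of an element of $R$ and of commutators of words in the $x_j$. These elements of $R$ lie in a finitely generated subgroup with finite abelianisation, and adjoining the $x_i$ to it gives another such subgroup. So each $x_i$ lies in $R$. Hence $K$ is locally indicable, and $B$ is torsion-free.

As $H_1(W;\Q B)=H_1(R;\Q)=0$, we have $H^1(W;\Q B)=H^1(B;\Q B)$. Also $H^2(W,T;\Q B)=0$ by Proposition \ref{drill}. So $H^1(B;\Q B)$ maps onto $H^1(T;\Q B)$. If $\mu$ were trivial in $B$, we would have $B=G'$. Then the first of these groups would be zero, while the second would contain $H^1(C;\Q G')\ne0$. So $\mu$ has infinite order in $K$, and $A$ embeds in $B$.

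If $B=B_1*B_2$, we may assume that $A\subset B_1$. Then $G'$ is the free product of $B_2$ with a quotient of $B_1$ which contains $C$, so $B_2$ is trivial. Hence $B$ has one end, and $H^1(B;\Q B)=0$. As $H^0(T;\Q B)=0$, it follows that $H_2(W;\Q B)\cong H^1(W,T;\Q B)=0$. Further $H_3(W;\mathcal{M})\cong H^0(W,T;\mathcal{M})=0$ for every module $\mathcal{M}$.

Thus the chain complex of $W$ over $\Q B$ begins a finitely generated free resolution of $\Q$, up to degree $4$, and $H_3(B;\mathcal{M})=0$ for all $\Q B$-modules $\mathcal{M}$. The module of $1$-cycles is therefore finitely presented and flat, and so is projective. Hence $B$ is $FP$ over $\Q$, of dimension at most $2$. So $H^i(B,\{A\};\Q B)$ vanishes for $i>3$. For $i\le3$ it equals $H^i(W,T;\Q B)\cong H_{3-i}(W;\Q B)$, which is the trivial module $\Q$ if $i=3$ and is zero otherwise.
\end{proof}

\section{Recognition of $3$-manifold groups\label{recognition}}

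We can now prove our main result. By section \ref{prelim}, its hypotheses hold for finitely presented $PD_3$-groups which are linear over $\mathbb{C}$.

\begin{theorem}\label{main}
Let $G$ be a finitely presented, residually finite $PD_3$-group which has a subgroup of finite index satisfying the Atiyah Conjecture. Then the following conditions are equivalent.
\begin{enumerate}
\item $G$ is the fundamental group of a closed aspherical $3$-manifold.
\item $G$ contains a surface group.
\item $G$ has a nontrivial almost invariant subset over some subgroup.
\item $G$ has a finitely generated subgroup of infinite index which is not free.
\end{enumerate}
\end{theorem}

\begin{remark}
The subgroup in 3) need not be finitely generated. The Geometrisation Theorem is used only to show that 1) implies 2), and to pass from a subgroup of finite index to $G$.
\end{remark}

\begin{proof}
Each condition holds for $G$ if and only if it holds for a given subgroup of finite index. For 1), this is a known consequence of geometrisation; see section 5 of \cite{Hi}. For 4), we use the fact that a torsion-free virtually free group is free. So we may assume that $G$ is orientable and satisfies the Atiyah Conjecture. In particular $G$ is a rational $PD_3$-group.

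Condition 1) implies 2) by geometrisation and the theorem of Kahn and Markovic \cite{KM}, and 2) implies 3) by Proposition \ref{core}. If $G$ has a nontrivial almost invariant subset over $H$, then $H$ has infinite index and $H_2(H;\Q)\ne0$. So $H$ is not locally free, and 3) implies 4). A subgroup as in 4) has a one-ended free factor, so 4) implies 2) by Corollary \ref{FP2} and Proposition \ref{core}.

It remains to show that 2) implies 1). Let $S$ be a surface subgroup, and let $C$ be a maximal abelian subgroup of $G$ which meets $S$ nontrivially. Abelian subgroups of $PD_3$-groups are finitely generated \cite{Ca}, so $C$ is free abelian of rank at most $3$. As $G$ is residually finite, the profinite closure of $C$ in $G$ is abelian, and so $C$ is separable. If $C$ has rank $3$, then it has finite index by (P1), and we are done.

Suppose that $C$ has rank $2$, and let $X$ be a half-space over $C$. By Theorem \ref{SS} and separability, there is a subgroup $G'\supset C$ of finite index such that no $G'$-translate of $X$ crosses $X$. So $G'$ splits over a surface group commensurable with $C$. The vertex groups form rational $PD_3$-pairs by (P3), and they are locally indicable by Proposition \ref{indicable}. By Theorem \ref{haken} they come from aspherical manifolds. Gluing these together realises $G'$.

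Finally suppose that $C$ is cyclic. Propositions \ref{drill} and \ref{rational} give a subgroup $G'$ of finite index, a rational $PD_3$-pair $(B,\{A\})$, and a surjection $B\to G'$ whose kernel is locally indicable and is normally generated by the primitive element $\mu$ of $A$. Now $B$ has infinite index in its double. So Proposition \ref{indicable} applies to each nontrivial finitely generated subgroup of $B$, and shows that $B$ is locally indicable. By Theorem \ref{haken}, $B$ is the fundamental group of a compact $3$-manifold whose boundary is a torus carrying $A$. Dehn filling along $\mu$ gives a closed $3$-manifold with fundamental group $G'$. As $G'$ is torsion-free and has one end, it is carried by a single prime summand, and this summand is aspherical.
\end{proof}

\begin{corollary}
Let $G$ be a finitely presented $PD_3$-group which is linear over $\mathbb{C}$. If some subgroup of finite index splits, or if $G$ contains $\Z\times\Z$, then $G$ is the fundamental group of a closed aspherical $3$-manifold.
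\end{corollary}

\section{Extensions\label{extensions}}

Wu and Ye \cite{WY} have recently shown that the fundamental group of every compact $3$-manifold is linear over $\mathbb{C}$. Together with their result, the Main Theorem characterises the fundamental groups of closed aspherical $3$-manifolds. They are exactly the finitely presented $PD_3$-groups which are linear over $\mathbb{C}$ and have a nontrivial almost invariant subset.

We have not answered Wall's question in general, even for linear groups. What we have shown is that, in a finitely presented counterexample which is linear over $\mathbb{C}$, every subgroup of infinite index is locally free. In the drilling argument the surface was used only to prove Proposition \ref{local}. So to remove the remaining case, it would suffice to find one separable infinite cyclic subgroup $C$ for which the conclusion of that proposition holds. This is a weak form of tameness for the cover $M_C$, and we do not know how to prove it without a surface. Finite presentability was needed in order to drill, and residual finiteness in order to separate $C$. The Atiyah Conjecture for $G$ was used only through Lemma \ref{count}.

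\end{document}
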